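\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hV}{\widehat V}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Growth of Sobolev norms for Hartree equations]
{Growth of Sobolev norms for the Schr\"odinger--Poisson and Hartree equations on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $s>1$, the Schr\"odinger--Poisson system on $\T^d$, $d\ge2$, has smooth solutions which are arbitrarily small in $H^s$ at time zero and arbitrarily large at a later time. The interaction may be attractive or repulsive. The same holds for every Hartree equation whose kernel is asymptotically homogeneous of negative degree in Fourier space, including the Yukawa and Riesz potentials. We also obtain norm inflation at almost constant density for the quantum Euler--Poisson system.

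The proof uses no heteroclinic chain. We put a large mass in the zero mode and cancel the resulting frequency shifts by auxiliary modes of negligible mass. This reduces the resonant dynamics to a chain of three-wave interactions, along which transport is ballistic because of a convexity identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns the transfer of energy to high frequencies for nonlocal Schr\"odinger equations with periodic boundary conditions, in dimension $d\ge2$. We study the Hartree equation
\begin{equation}\label{eq:H}
\ii\partial_tu=-\Delta u+(V*|u|^2)\,u,\qquad t\in\R,\quad x\in\T^d:=(\R/2\pi\Z)^d,
\end{equation}
where $V*$ is the Fourier multiplier associated with a bounded, real and even sequence $(\hV(k))_{k\in\Z^d}$. The main example is the Coulomb kernel
\begin{equation}\label{eq:coulomb}
\hV(k)=\gamma|k|^{-2}\quad(k\ne0),\qquad \hV(0)=0,\qquad\gamma=\pm1,
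\end{equation}
for which \eqref{eq:H} is the \emph{Schr\"odinger--Poisson system}.

Equation \eqref{eq:H} is the mean-field model of a Bose gas with pair interaction $V$. With Coulomb or Yukawa kernels it describes charged and self-gravitating condensates, as well as light in nonlocal media. For these models, weak turbulence theory predicts a flux of energy towards small scales, see Skipp--L'vov--Nazarenko \cite{SLN}.

Smooth solutions conserve the mass $\sum_n|u_n|^2$ and the energy
\[
\sum_n|n|^2|u_n|^2+\frac12\sum_k\hV(k)\,\big|(|u|^2)_k\big|^2 ,
\]
where $f_n$ denotes the $n$-th Fourier coefficient of $f$. For the Coulomb kernel in dimensions two and three, these quantities control the $H^1$ norm. Growth of an $H^s$ norm with $s>1$ is then a deterministic expression of the cascade.

Sohinger \cite{Soh} proved polynomial upper bounds for the Sobolev norms of solutions to Hartree equations on $\T^2$. For the Schr\"odinger--Poisson system on the circle, Bernier--Camps--Gr\'ebert--Wang \cite{BCGW} showed that most small Gevrey solutions stay small for very long times. In the direction of instability, the closest result is due to Giuliani--Guardia--Martin--Pasquali \cite{GGMP}. For kernels which are nearly constant on the differences of a finite set of modes, they construct solutions of \eqref{eq:H} exchanging energy in a chaotic way. These exchanges do not produce growth of Sobolev norms, and the problem of obtaining such growth is discussed and left open in \cite[Section 1.2]{GGMP}. To our knowledge it has remained open for the Coulomb kernel, and for the other standard kernels with $\hV(k)\to0$.

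We solve this problem under the following assumption.

\smallskip
\noindent\textbf{Assumption (H).} \emph{There are $\alpha>0$ and a continuous, even function $W\colon\R^d\setminus\{0\}\to\R$, homogeneous of degree $-\alpha$ and not identically zero, and there are positive integers $q_i\to\infty$ and numbers $\lambda_i>0$, such that}
\[
\sup_i\,\sup_{k\ne0}\frac{|\hV(q_ik)|}{\lambda_i}<\infty,\qquad
\lim_{i\to\infty}\frac{\hV(q_ik)}{\lambda_i}=W(k)\quad\text{for all }k\in\Z^d\setminus\{0\}.
\]

If $\hV(k)=W(k)+o(|k|^{-\alpha})$ as $|k|\to\infty$, then (H) holds with $q_i=i$ and $\lambda_i=i^{-\alpha}$. This covers the Coulomb kernel, the Yukawa kernels $\pm(\mu^2+|k|^2)^{-1}$ and the Riesz kernels $\pm|k|^{-\alpha}$. No isotropy or sign condition is imposed on $W$. Some oscillating kernels are also allowed. For the periodized indicator function of a ball of radius $R$ in dimension three, $\hV(k)$ is a multiple of $|k|^{-2}\cos(R|k|)+O(|k|^{-3})$, and Dirichlet's approximation theorem gives $q_i\to\infty$ with $\cos(q_iR|k|)\to1$ for all $k$.

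Our first main result is the following.

\begin{theorem}\label{th:main}
Let $d\ge2$ and assume \textup{(H)}. For every $s>1$, $\varepsilon>0$ and $\cK>0$ there exist $T>0$ and a smooth solution $u$ of \eqref{eq:H} on $[0,T]\times\T^d$, whose initial datum is a trigonometric polynomial, such that
\[
\|u(0)\|_{H^s}\le\varepsilon,\qquad\|u(T)\|_{H^s}\ge\cK .
\]
\end{theorem}

Thus the zero solution is strongly unstable in $H^s$ for every $s>1$. The range is optimal at its lower end: for the Coulomb kernel on $\T^2$ and $\T^3$, solutions which are small in $H^1$ remain small in $H^1$.

Our second result concerns the hydrodynamic form of the Schr\"odinger--Poisson system, namely the quantum Euler--Poisson system with background density $m>0$,
\begin{equation}\label{eq:QEP}
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho v)=0,\\[2pt]
\partial_tv+(v\cdot\nabla)v+2\nabla\Phi=2\nabla\Big(\dfrac{\Delta\sqrt\rho}{\sqrt\rho}\Big),\\[6pt]
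-\Delta\Phi=\gamma(\rho-m).
\end{cases}
\end{equation}

\begin{theorem}\label{th:QEP}
Let $d\ge2$, $\gamma=\pm1$, $m>0$ and $s>1$. For every $\varepsilon\in(0,m)$ and $\cK>0$ there exist $T>0$ and a smooth irrotational solution of \eqref{eq:QEP} on $[0,T]\times\T^d$ such that
\[
\sup_{t\in[0,T]}\|\rho(t)-m\|_{L^\infty}\le\varepsilon,\qquad
\frac{\|\rho(T)\|_{H^s}+\|v(T)\|_{H^{s-1}}}{\|\rho(0)\|_{H^s}+\|v(0)\|_{H^{s-1}}}\ge\cK .
\]
\end{theorem}

Here the density $m$ is arbitrary, and the initial state is not claimed to be $H^s$-close to the equilibrium. The corresponding statement for the quantum Euler equations with a local pressure law is due to Giuliani--Scandone \cite{GS}.

\subsection{Connection with the resonant system and cascades close to a condensate}

Both theorems follow from a result on the resonant system associated with the limit kernel $W$. From now on we set $W(0):=0$. If $n=n_1-n_2+n_3$, we write
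\[
\Omega:=|n_1|^2-|n_2|^2+|n_3|^2-|n|^2=-2(n_1-n_2)\cdot(n_3-n_2).
\]
The resonant system is
\begin{equation}\label{eq:res}
\ii\frac{dZ_n}{d\tau}=\mathcal N(Z)_n:=\sum_{\substack{n_1-n_2+n_3=n\\ \Omega=0}}W(n_1-n_2)\,Z_{n_1}\overline{Z_{n_2}}Z_{n_3}.
\end{equation}
We use the seminorm $[Z]_s:=(\sum_n|n|^{2s}|Z_n|^2)^{1/2}$.

\begin{theorem}\label{th:res}
Let $d\ge2$, and let $W$ be as in \textup{(H)}. For every $s>1$, $K>0$ and $\delta>0$ there exist $\tau_*>0$ and a solution $Z$ of \eqref{eq:res}, supported on a fixed finite subset of $\Z^d$, such that
\[
\sum_n|Z_n(\tau)|^2=1,\qquad\sum_{n\ne0}|Z_n(\tau)|\le\delta\qquad\text{for all }\tau\in[0,\tau_*],
\]
and $[Z(\tau_*)]_s\ge K\,[Z(0)]_s>0$.
\end{theorem}

Almost all the mass of these solutions sits in the zero mode, which we call the \emph{condensate}. It does not contribute to $[Z]_s$, but it mediates all the exchanges of energy.

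\medskip\noindent\textbf{Overview of results on the growth of Sobolev norms.}
The problem was put forward by Bourgain \cite{Bou}. For the cubic NLS on $\T^2$, which corresponds to $\hV\equiv1$, the analogue of Theorem \ref{th:main} was proved by Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}, and Guardia--Kaloshin \cite{GK} estimated the time of growth. There are results of this kind for analytic nonlinearities \cite{GHP}, irrational tori \cite{GG}, linear convolution potentials \cite{Gua,Giu}, multiplicative potentials \cite{BGL} and quasilinear equations \cite{CGIS}. Recently Chen \cite{Chen} constructed solutions of the cubic NLS on $\T^2$ whose $H^s$ norm tends to infinity, and announced the sharp rate of growth \cite{Chen2}. In all these works the nonlinearity is local.

The scheme of \cite{CKSTT} follows a chain of heteroclinic connections in a finite dimensional model. As explained in \cite{GGMP}, it does not carry over to a generic Hartree kernel: the model with two generations is no longer integrable, and the tori to be connected lie on different energy levels. Both obstacles come from the dependence of the nonlinear frequency shifts on the mode. We use this same dependence to prescribe the shifts.

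Several ingredients of our proof have precedents. The approximation in $\ell^1$, and the removal of unwanted rectangles by a generic choice of frequencies, go back to \cite{CKSTT}. Dilating the frequency set to suppress nonresonant interactions is a technique of \cite{Giu}, used at fixed mass in \cite{GS}. Chen \cite{Chen} uses rectangles with one large vertex, which act as three-wave interactions, and matches frequencies through auxiliary harmonics. His rectangles form a binary tree, and the matching rests on the integrability of the one-dimensional cubic NLS, which is not available here. Our argument differs in the tuning of frequencies by nearby modes (Lemma \ref{le:tune}), and in the use of a linear chain obeying a convexity identity of virial type (Proposition \ref{pr:chain}).

\subsection{Open problems and perspectives}

Our solutions depend on the prescribed growth $\cK$, and we do not give an explicit bound for $T$. Whether the Schr\"odinger--Poisson system has a single solution with unbounded $H^s$ norm remains open. So does the orbital instability in $H^s$ of a linearly stable plane wave of given amplitude.

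Assumption (H) excludes kernels such as the Gaussian, for which the relevant couplings do not have comparable sizes at any large scale. The construction also needs exact right angles between frequencies, so it does not treat the circle or general irrational tori.

\medskip\noindent\textbf{Notation.}
We write $f=\sum_nf_ne^{\ii n\cdot x}$ and use the norms
\[
\|f\|_{H^s}^2:=|f_0|^2+\sum_{n\ne0}|n|^{2s}|f_n|^2,\qquad\|f\|_{\ell^1}:=\sum_n|f_n|\ge\|f\|_{L^\infty}.
\]
A \emph{right triangle} is a set of three distinct points $x,y,z$ such that $(y-x)\cdot(z-x)=0$ for one of its vertices $x$. This vertex is then unique.

\section{Proof of the main results}

Here we deduce Theorems \ref{th:main} and \ref{th:QEP} from Theorem \ref{th:res}, which is proved in Section \ref{sec:res}. We first show that \eqref{eq:res} governs the Hartree flow on the dilated lattices $q_i\Z^d$.

\begin{proposition}\label{pr:approx}
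Assume \textup{(H)}. Let $Z$ be a solution of \eqref{eq:res} on $[0,\tau_*]$, supported on a fixed finite subset of $\Z^d$, with $\sum_n|Z_n|^2=1$. Let $(A_i)$ be a bounded sequence of positive numbers, and set $T_i:=\tau_*/(\lambda_iA_i^2)$. For $i$ large, the solution $u^{(i)}$ of \eqref{eq:H} with datum $A_i\sum_nZ_n(0)e^{\ii q_in\cdot x}$ is defined and smooth on $[0,T_i]\times\T^d$. It has the form
\begin{equation}\label{eq:ansatz}
u^{(i)}(t,x)=A_i\,e^{-\ii\hV(0)A_i^2t}\sum_{n\in\Z^d}U^{(i)}_n(\lambda_iA_i^2t)\,e^{\ii q_in\cdot x-\ii q_i^2|n|^2t},
\end{equation}
and $\sup_{[0,\tau_*]}\|U^{(i)}-Z\|_{\ell^1}\to0$ as $i\to\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{le:cauchy}, $u^{(i)}$ has Fourier support in $q_i\Z^d$, has mass $A_i^2$, and exists and is smooth as long as its $\ell^1$ norm stays bounded. Define $U=U^{(i)}$ by \eqref{eq:ansatz}, and set
\[
W_i(k):=\frac{\hV(q_ik)}{\lambda_i}\quad(k\ne0),\qquad W_i(0):=0,\qquad\kappa_i:=\frac{q_i^2}{\lambda_iA_i^2}.
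\]
The first exponential in \eqref{eq:ansatz} removes the contribution of $\hV(0)$, and we obtain
\[
\ii\frac{dU_n}{d\tau}=\mathcal N_i(\tau,U)_n:=\sum_{n_1-n_2+n_3=n}W_i(n_1-n_2)\,e^{-\ii\kappa_i\Omega\tau}\,U_{n_1}\overline{U_{n_2}}U_{n_3},\qquad U(0)=Z(0).
\]
There is $k\in\Z^d$ with $W(k)\ne0$. Since $\hV$ is bounded, (H) applied to this $k$ shows that $(\lambda_i)$ is bounded. Hence $\kappa_i\to\infty$.

Consider
\[
E_i(\tau):=\int_0^\tau\big(\mathcal N_i(\tau',Z(\tau'))-\mathcal N(Z(\tau'))\big)\,d\tau'.
\]
It is a sum over a finite set of triples which does not depend on $i$. The terms with $\Omega=0$ tend to zero because $W_i\to W$ pointwise. The terms with $\Omega\ne0$ are $O(\kappa_i^{-1})$, by an integration by parts. Therefore $e_i:=\sup_{[0,\tau_*]}\|E_i\|_{\ell^1}\to0$.

Let $C:=3\sup_{i,k}|W_i(k)|\,(1+\sup_{[0,\tau_*]}\|Z\|_{\ell^1})^2$, which is finite by (H). As long as $\|U-Z\|_{\ell^1}\le1$, Young's inequality gives
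\[
\|U(\tau)-Z(\tau)\|_{\ell^1}\le e_i+C\int_0^\tau\|U-Z\|_{\ell^1}\,d\tau',
\]
so that $\|U(\tau)-Z(\tau)\|_{\ell^1}\le e_ie^{C\tau_*}$. For $i$ large this is smaller than $1/2$. By continuity, the solution exists and obeys this bound on all of $[0,\tau_*]$.
\end{proof}

\begin{proposition}\label{pr:growth}
Assume \textup{(H)}, fix $s>1$, $K>0$, $\delta>0$, and let $Z$ be given by Theorem \ref{th:res} with parameters $s,3K,\delta$. In the setting of Proposition \ref{pr:approx}, for $i$ large we have
\begin{gather}
A_iq_i^s[Z(0)]_s\le\|u^{(i)}(0)\|_{H^s}\le\sqrt2\,A_iq_i^s[Z(0)]_s,\label{eq:size}\\
\|u^{(i)}(T_i)\|_{H^s}\ge K\,\|u^{(i)}(0)\|_{H^s},\label{eq:ratio}\\
\sup_{t\in[0,T_i]}\|u^{(i)}(t)-A_ie^{\ii\varphi(t)}\|_{L^\infty}\le4\delta A_i,\label{eq:close}
\end{gather}
where $\varphi(t)$ is an argument of the zero Fourier coefficient of $u^{(i)}(t)$.
\end{proposition}

\begin{proof}
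We have $\|u^{(i)}(0)\|_{H^s}^2=A_i^2(|Z_0(0)|^2+q_i^{2s}[Z(0)]_s^2)$, which gives \eqref{eq:size}. At time $T_i$ we keep only the finitely many modes $q_in$ with $n$ in the support of $Z$. For $i$ large,
\[
\|u^{(i)}(T_i)\|_{H^s}\ge\tfrac12A_iq_i^s[Z(\tau_*)]_s\ge\tfrac32KA_iq_i^s[Z(0)]_s,
\]
and \eqref{eq:ratio} follows. Finally, $\sum_{n\ne0}|U_n^{(i)}|\le2\delta$ for $i$ large. Since $\sum_n|U^{(i)}_n|^2=1$, also $0\le1-|U^{(i)}_0|\le2\delta$. These two bounds give \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Proposition \ref{pr:growth} with $K=2\cK/\varepsilon$, $\delta=1$ and $A_i=\varepsilon/(2q_i^s[Z(0)]_s)$. For $i$ large, \eqref{eq:size} gives $\varepsilon/2\le\|u^{(i)}(0)\|_{H^s}\le\varepsilon$, and \eqref{eq:ratio} gives $\|u^{(i)}(T_i)\|_{H^s}\ge\cK$.
\end{proof}

For Theorem \ref{th:QEP} we need the following equivalence of norms.

\begin{proposition}[{\cite[Proposition 2.1]{GS}}]\label{pr:GS}
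Let $s>1$ and $m>0$. There is $M=M(s,m)>1$ such that, if $u=|u|e^{\ii\theta}\in H^s(\T^2)$ and $\|u-\sqrt m\,e^{\ii\varphi}\|_{L^\infty}\le\sqrt m/2$ for some constant $\varphi$, then
\[
M^{-1}\|u\|_{H^s}\le\big\||u|^2\big\|_{H^s}+\|\nabla\theta\|_{H^{s-1}}\le M\|u\|_{H^s}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:QEP}]
A solution on $\T^2$ defines a solution on $\T^d$ with the same norms, so we may take $d=2$. Apply Proposition \ref{pr:growth} to the kernel \eqref{eq:coulomb}, with $A_i=\sqrt m$, $\delta=\varepsilon/(10m)$ and $K=2M^2\cK$. Let $u=u^{(i)}$ and $T=T_i$ for a large $i$.

Since $4\delta<1/2$, estimate \eqref{eq:close} allows us to write $u=\sqrt\rho\,e^{\ii\theta}$, with $\rho>0$ and $\theta$ smooth and real on $[0,T]\times\T^2$. It also gives $|\rho-m|\le\frac52\sqrt m\cdot4\delta\sqrt m=\varepsilon$. The mean of $\rho$ is $m$, so $\Phi:=V*\rho$ solves the Poisson equation in \eqref{eq:QEP}. Separating real and imaginary parts in \eqref{eq:H}, we find
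\[
\partial_t\rho+2\operatorname{div}(\rho\nabla\theta)=0,\qquad\partial_t\theta+|\nabla\theta|^2+\Phi=\frac{\Delta\sqrt\rho}{\sqrt\rho}.
\]
Hence $\rho$ and $v:=2\nabla\theta$ solve \eqref{eq:QEP}. By Proposition \ref{pr:GS} and \eqref{eq:ratio}, the quotient in the statement is at least $K/(2M^2)=\cK$.
\end{proof}

\section{Growth of Sobolev norms for the resonant system}\label{sec:res}

This section contains the proof of Theorem \ref{th:res}.

\medskip\noindent\textbf{Idea and plan of the proof.}
We construct frequencies $a_0,\dots,a_L$ and $b_0,\dots,b_{L-1}$ with $a_{j+1}=a_j+b_j$ and $a_j\perp b_j$. The $b_j$ have length of order one, so $|a_j|^2$ grows linearly in $j$. Initially $a_0$ and all the $b_j$ carry unit mass, and $[Z]_s^2$ is of order $L$. If the mass at $a_0$ travels along a fixed proportion of the chain, absorbing the modes $b_j$ on its way, then $[Z]_s^2$ becomes at least of order $L^s$.

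The points $0,a_j,a_{j+1},b_j$ form a resonant rectangle. If the condensate has a large amplitude $B$, this rectangle acts as a three-wave interaction of strength $B$, which dominates the quartic interactions among the other modes. However, the condensate also shifts the frequency of each mode $n$ by $B^2W(n)$, and these unequal shifts destroy the resonance. We equalize them by placing an auxiliary mode very close to each $n$. Since $W$ is singular at the origin, this mode can have arbitrarily small mass and still shift the frequency of $n$ by any prescribed positive amount, with almost no effect on the others.

The parameters are chosen in this order: the length $L$, the set of frequencies, the amplitude $B$, and the auxiliary modes.

\medskip\noindent\textbf{Preliminary reductions.}
System \eqref{eq:res} makes sense for finitely supported sequences indexed by $\Q^d$. If $Z$ is a solution, so are $\beta Z(\beta^2\tau)$ for $\beta>0$, and the dilated sequence $\widetilde Z_{Nn}(\tau):=Z_n(N^{-\alpha}\tau)$ for a positive integer $N$. We can thus normalize the mass and clear denominators at the end. It suffices to find a solution supported on a finite subset of $\Q^d$, with constant mass, such that
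\begin{equation}\label{eq:goal}
[Z(\tau_*)]_s\ge K[Z(0)]_s>0,\qquad\sup_{[0,\tau_*]}\sum_{n\ne0}|Z_n|\le\delta\Big(\sum_n|Z_n|^2\Big)^{1/2}.
\end{equation}
Multiplying $W$ by a positive constant rescales time, and replacing $W$ by $-W$ amounts to complex conjugation. Since rational directions are dense, we may therefore assume that
\begin{equation}\label{eq:f}
W(f/|f|)=1\qquad\text{for some }f\in\Z^d\setminus\{0\}.
\end{equation}

The condition $\Omega=0$ holds if $n_1=n_2$, if $n_3=n_2$, or if $n_1,n_2,n_3$ form a right triangle with right angle at $n_2$. The first case does not contribute, because $W(0)=0$. Hence \eqref{eq:res} reads
\begin{equation}\label{eq:res2}
\ii\frac{dZ_n}{d\tau}=\Big(\sum_kW(n-k)|Z_k|^2\Big)Z_n+\sum{}^{\perp}\,W(n_1-n_2)\,Z_{n_1}\overline{Z_{n_2}}Z_{n_3},
\end{equation}
where $\sum^\perp$ runs over the ordered triples of the third kind with $n_1-n_2+n_3=n$.

\subsection{The \texorpdfstring{$\Lambda$}{Lambda} set}

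Set $r_0:=4^{-1/\alpha}$ and $r_1:=5^{1/\alpha}$.

\begin{proposition}\label{pr:Lambda}
There is $a_0\in\Z^d\setminus\{0\}$, depending only on $W$, with the following property. For every $L\ge1$ and $\eta>0$ there is a set
\[
\Lambda=\{0\}\cup\{a_0,\dots,a_L\}\cup\{b_0,\dots,b_{L-1}\}\subset\Q^d
\]
of $2L+2$ distinct points such that, for $0\le j<L$,
\begin{itemize}
\item[(P1)] $a_{j+1}=a_j+b_j$, \ $a_j\cdot b_j=0$ \ and \ $r_0<|b_j|<r_1$;
\item[(P2)] the number $c_j:=W(a_j)+W(b_j)$ satisfies $|c_j-1|<\eta$;
\end{itemize}
and moreover
\begin{itemize}
\item[(P3)] every right triangle in $\Lambda$ is contained in one of the rectangles $R_j:=\{0,a_j,a_{j+1},b_j\}$.
\end{itemize}
In particular $|a_j|^2\ge jr_0^2$.
\end{proposition}

\begin{proof}
Take $e\in\Z^d\setminus\{0\}$ orthogonal to $f$, and let $\Pi$ be the plane spanned by $e$ and $f$. Let $\mathcal C$ be the cone of nonzero vectors of $\Pi$ making an angle at most $\vartheta$ with $e$. By \eqref{eq:f} we can fix $\vartheta\in(0,\pi/4)$ so small that $1/2\le W(\omega)\le2$ for every unit vector $\omega\in\Pi$ orthogonal to some element of $\mathcal C$. Let $a_0$ be a positive integer multiple of $e$, so long that $r_1\le\vartheta|a_0|$ and $|W(a)|\le1/2$ whenever $|a|\ge|a_0|$.

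We construct $\Lambda_j:=\{0,a_0,\dots,a_j,b_0,\dots,b_{j-1}\}\subset\Pi\cap\Q^d$ by induction. Besides (P1), (P2) and $a_j\in\mathcal C$, we require:
\begin{itemize}
\item[(i)] the listed points are distinct, and each right triangle in $\Lambda_j$ lies in some $R_l$ with $l<j$;
\item[(ii)] $\{0,a_j\}$ is the only pair of distinct points of $\Lambda_j$ whose difference is parallel to $a_j$.
\end{itemize}
These hold for $j=0$. Assume that they hold for some $j$.

\smallskip\noindent\textbf{Step one: an interval of candidates.}
Let $g\in\Pi$ be a nonzero rational vector orthogonal to $a_j$. Orient it so that $a_j+\lambda g$ turns towards $e$ as $\lambda$ increases from zero; if $a_j$ is parallel to $e$, either orientation will do. We look for
\[
b:=b_j=\lambda g,\qquad a:=a_{j+1}=a_j+\lambda g,\qquad\lambda>0.
\]
Since $|a_j|\ge|a_0|$, the equation $W(a_j)+W(\lambda g)=1$ has a positive solution, determined by
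\[
|\lambda g|^\alpha=\frac{W(g/|g|)}{1-W(a_j)}\in\big[\tfrac13,4\big].
\]
So (P1) and (P2) hold for all $\lambda$ in a nonempty open interval $I$. For such $\lambda$, the angle between $a_j$ and $a$ is at most $r_1/|a_0|\le\vartheta$. By the choice of orientation, $a\in\mathcal C$.

\smallskip\noindent\textbf{Step two: property (i).}
We show that it holds for $\Lambda_{j+1}$ except for finitely many $\lambda$. Call the points of $\Lambda_j$ old, and $a,b$ new. We have $a\ne b$, and a new point equals an old one only for finitely many $\lambda$. There are three kinds of right angle involving a new point.

(a) The angle is at a new point between two old ones, or at an old point between the two new ones. This is a quadratic equation for $\lambda$ with leading coefficient $|g|^2\ne0$.

(b) The angle is at an old point $x$, between an old point $y\ne x$ and a new point $z+\lambda g$, where $z\in\{0,a_j\}$. The equation is
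\[
(z-x)\cdot(y-x)+\lambda\,g\cdot(y-x)=0.
\]
If it holds identically, then $y-x$ is parallel to $a_j$, so $\{x,y\}=\{0,a_j\}$ by (ii). The triangle then lies in $R_j$.

(c) The angle is at one new point, between the other new point and an old point $x$. The equation is $x\cdot a_j=0$ or $(x-a_j)\cdot a_j=0$. If $x\in\{0,a_j\}$, the triangle lies in $R_j$. Otherwise $\{0,a_j,x\}$ would be a right triangle in $\Lambda_j$, with right angle at $0$ or at $a_j$. By (i) it would lie in $R_{j-1}$. This is impossible, because $0$ and $a_j$ are opposite vertices of $R_{j-1}$.

\smallskip\noindent\textbf{Step three: property (ii).}
In the basis $(a_j,g)$ of $\Pi$ we have $a=(1,\lambda)$ and $b=(0,\lambda)$. For old points $x=(x_1,x_2)$ and $y=(y_1,y_2)$,
\begin{align*}
\det(a,y-x)&=(y_2-x_2)-\lambda(y_1-x_1),&\det(a,a-b)&=-\lambda,\\
\det(a,a-x)&=\lambda x_1-x_2,&\det(a,b-x)&=\lambda(1+x_1)-x_2.
\end{align*}
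The first polynomial is nonzero if $x\ne y$, and the third if $x\ne0$. The last is nonzero unless $x=-a_j$, which is excluded by (ii). Thus (ii) holds for $\Lambda_{j+1}$ except for finitely many $\lambda$.

Any rational $\lambda\in I$ outside the finite exceptional set completes the induction. The last assertion follows from $|a_{j+1}|^2=|a_j|^2+|b_j|^2$.
\end{proof}

\subsection{Tuning of the frequencies}

Given $\Lambda$, set $D:=1+\max_{n\in\Lambda}|W(n)|$.

\begin{lemma}\label{le:tune}
For every $B\ge1$ there are points $n^*\in\Q^d\setminus\Lambda$, pairwise distinct, and numbers $\mu_n>0$, indexed by $n\in\Lambda$, such that:
\begin{itemize}
\item[(T1)] every right triangle in $S:=\Lambda\cup\{n^*:n\in\Lambda\}$ is contained in $\Lambda$;
\item[(T2)] $\sum_{k\in\Lambda}W(n-k^*)\,\mu_k=B^2\big(D-W(n)\big)$ for all $n\in\Lambda$;
\item[(T3)] $\sum_{n}\sqrt{\mu_n}\le1$ and $\sum_n|n^*|^{2s}\mu_n\le1$.
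\end{itemize}
\end{lemma}

\begin{proof}
For $r>0$, the set
\[
O_r:=\{y\in\R^d:\ 0<|y|<r,\ W(y)>\tfrac12|y|^{-\alpha}\}
\]
is open, and nonempty by \eqref{eq:f}. Choose rational points $n^*\in n+O_r$ one at a time. To keep (T1) and distinctness, each new point only has to avoid finitely many points, hyperplanes and spheres, so the choice is possible.

In the unknowns $\nu_k:=W(k-k^*)\mu_k$, system (T2) becomes
\[
\nu_n+\sum_{k\ne n}\frac{W(n-k^*)}{W(k-k^*)}\,\nu_k=B^2\big(D-W(n)\big).
\]
As $r\to0$, the numerators $W(n-k^*)$ with $k\ne n$ stay bounded, while $W(k-k^*)>\frac12r^{-\alpha}$. Hence for $r$ small the system has a unique solution, and $\nu_n\to B^2(D-W(n))>0$ as $r\to0$. It follows that $0<\mu_n\le2r^\alpha\nu_n$ for $r$ small, and (T3) holds after decreasing $r$.
\end{proof}

By (P3) and (T1), the fourth vertex of any right triangle in $S$ belongs to $S$. So the sequences supported on $S$ form a finite dimensional invariant subspace for \eqref{eq:res2}. On this subspace, the only terms in $\sum^\perp$ come from the rectangles $R_j$. Since $W$ is even, $R_j$ contributes
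\begin{equation}\label{eq:rect}
\begin{aligned}
&c_jZ_{a_j}Z_{b_j}\overline{Z_{0}}&&\text{for }n=a_{j+1},&\qquad&c_jZ_{a_j}Z_{b_j}\overline{Z_{a_{j+1}}}&&\text{for }n=0,\\
&c_jZ_0Z_{a_{j+1}}\overline{Z_{b_j}}&&\text{for }n=a_j,&\qquad&c_jZ_0Z_{a_{j+1}}\overline{Z_{a_j}}&&\text{for }n=b_j.
\end{aligned}
\end{equation}
The first term in \eqref{eq:res2} only rotates phases. Therefore each $|Z_{n^*}|$ is constant, and by \eqref{eq:rect} so is $\sum_{n\in\Lambda}|Z_n|^2$. In particular these solutions are global and have constant mass.

From now on, $Z$ is the solution with initial datum
\begin{equation}\label{eq:datum}
Z_0=B,\qquad Z_{a_0}=1,\qquad Z_{a_j}=0\ \ (j\ge1),\qquad Z_{b_j}=\ii,\qquad Z_{n^*}=\sqrt{\mu_n}.
\end{equation}
Let $\Lambda':=\Lambda\setminus\{0\}$. Introduce the time $\sigma:=B\tau$ and the unknowns $\zeta$, $z_n$ by
\[
Z_0(\tau)=B\,e^{-\ii B^2D\tau}\zeta(\sigma),\qquad Z_n(\tau)=e^{-\ii B^2D\tau}z_n(\sigma)\quad(n\in\Lambda').
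\]
Conservation of the mass on $\Lambda$ gives
\[
B^2(|\zeta|^2-1)=L+1-\sum_{k\in\Lambda'}|z_k|^2.
\]
Together with (T2), this shows that the frequency shift of each $n\in\Lambda$ is
\[
\sum_{k\in S}W(n-k)|Z_k|^2=B^2D+Q_n(z),
\]
where
\[
Q_n(z):=W(n)\Big(L+1-\sum_{k\in\Lambda'}|z_k|^2\Big)+\sum_{k\in\Lambda'}W(n-k)|z_k|^2 .
\]
The polynomials $Q_n$ depend on $\Lambda$, but not on $B$ or on the auxiliary modes. Denoting $d/d\sigma$ by a dot, we obtain from \eqref{eq:rect} the closed system
\begin{equation}\label{eq:B}
\begin{cases}
\ii\dot\zeta=B^{-1}Q_0(z)\,\zeta+B^{-2}\sum_jc_jz_{a_j}z_{b_j}\overline{z_{a_{j+1}}},\\[3pt]
\ii\dot z_{a_j}=B^{-1}Q_{a_j}(z)\,z_{a_j}+c_{j-1}\overline\zeta\,z_{a_{j-1}}z_{b_{j-1}}+c_j\zeta\,z_{a_{j+1}}\overline{z_{b_j}},\\[3pt]
\ii\dot z_{b_j}=B^{-1}Q_{b_j}(z)\,z_{b_j}+c_j\zeta\,z_{a_{j+1}}\overline{z_{a_j}}.
\end{cases}
\end{equation}
Here and below, terms with an index out of range are omitted. By \eqref{eq:datum}, the initial datum for \eqref{eq:B} does not depend on $B$.

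\subsection{Effective finite dimensional model}

If we put $B^{-1}=0$ in \eqref{eq:B}, the solution is $\zeta=1$, $z_{a_j}=x_j$, $z_{b_j}=\ii y_j$, where the real functions $x_0,\dots,x_L$ and $y_0,\dots,y_{L-1}$ solve
\begin{equation}\label{eq:chain}
\dot x_j=c_{j-1}x_{j-1}y_{j-1}-c_jx_{j+1}y_j,\qquad\dot y_j=-c_jx_jx_{j+1},
\end{equation}
with $x_0(0)=1$, $x_j(0)=0$ for $j\ge1$, and $y_j(0)=1$. For $j<L$, both $y_j^2$ and $\sum_{l\le j}x_l^2$ have derivative $-2c_jx_jx_{j+1}y_j$, while $\sum_{l\le L}x_l^2$ is constant. Hence
\begin{equation}\label{eq:cons}
\sum_{l=0}^Lx_l^2=1,\qquad y_j^2=\sum_{l=0}^jx_l^2\le1 .
\end{equation}
In particular the solution is global.

\begin{proposition}[Ballistic transport]\label{pr:chain}
Let $L\ge24$ and $c_j=1$ for all $j$. Then, for every $s\ge1$,
\[
\sum_{j=0}^Lj^s\,x_j(L/3)^2\ge(L/40)^s .
\]
\end{proposition}

\begin{proof}
Set
\[
X:=\sum_{j=0}^Lj\,x_j^2,\qquad P:=\sum_{j=0}^{L-1}x_jx_{j+1}y_j .
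\]
Then $\dot X=2P$ and $X(0)=P(0)=0$. When we differentiate $P$, the products $x_jx_{j+2}y_jy_{j+1}$ occur twice with opposite signs, and what remains is
\[
\dot P=\sum_{j=0}^{L-1}\Big(y_j^2\,(x_j^2-x_{j+1}^2)-x_j^2x_{j+1}^2\Big).
\]
By \eqref{eq:cons} we have $y_0^2=x_0^2$, $y_j^2-y_{j-1}^2=x_j^2$ and $y_{L-1}^2=1-x_L^2$. Summation by parts gives the identity
\begin{equation}\label{eq:virial}
\begin{aligned}
\dot P&=\sum_{j=0}^Lx_j^4-\sum_{j=0}^{L-1}x_j^2x_{j+1}^2-x_L^2\\
&=\frac{x_0^4+x_L^4}2+\frac12\sum_{j=0}^{L-1}(x_j^2-x_{j+1}^2)^2-x_L^2\ \ge\ \frac{x_0^4}{2}-x_L^2 .
\end{aligned}
\end{equation}
Thus $X$ is convex, up to a term coming from the far end of the chain.

To bound that term, let $F:=\sum_j4^jx_j^2$. Since $|y_j|\le1$,
\[
\dot F=6\sum_{j=0}^{L-1}4^jx_jx_{j+1}y_j\le\frac32\sum_{j=0}^{L-1}\big(4^jx_j^2+4^{j+1}x_{j+1}^2\big)\le3F .
\]
As $F(0)=1$, we get $x_L(\sigma)^2\le4^{-L}e^{3\sigma}$, and therefore
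\[
\int_0^{L/3}x_L^2\,d\sigma\le\frac13\Big(\frac e4\Big)^L\le\frac1{20}.
\]
On the other hand $|\dot x_0|=|x_1y_0|\le1$. So $x_0(\sigma)\ge1-\sigma$, and $\int_0^1\frac12x_0^4\,d\sigma\ge\frac1{10}$.

Integrating \eqref{eq:virial}, we find $P\ge-1/20$ on $[0,1]$ and $P\ge1/20$ on $[1,L/3]$. Consequently
\[
X(L/3)\ge-\frac1{10}+\frac1{10}\Big(\frac L3-1\Big)=\frac L{30}-\frac15\ge\frac L{40}.
\]
The claim follows from Jensen's inequality and \eqref{eq:cons}.
\end{proof}

\subsection{Approximation argument}

\begin{proposition}\label{pr:largeB}
Fix $s>1$ and $L\ge24$. There is $\eta>0$ such that, if $\Lambda$ is given by Proposition \ref{pr:Lambda} with these $L$ and $\eta$, then for all sufficiently large $B$ the solution of \eqref{eq:B} satisfies
\[
\sum_{j=0}^Lj^s|z_{a_j}(L/3)|^2\ge\frac12\Big(\frac L{40}\Big)^s,\qquad\sup_{[0,L/3]}\sum_{n\in\Lambda'}|z_n|^2\le L+2 .
\]
\end{proposition}

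\begin{proof}
The solution of \eqref{eq:chain} depends continuously on $(c_0,\dots,c_{L-1})$. By Proposition \ref{pr:chain}, there is $\eta=\eta(s,L)>0$ such that
\[
\sum_jj^sx_j(L/3)^2\ge\tfrac34(L/40)^s\qquad\text{whenever }\max_j|c_j-1|<\eta .
\]
Fix $\Lambda$ accordingly. The polynomials $Q_n$ are now fixed, and \eqref{eq:B} is an ordinary differential equation whose right-hand side is polynomial in the parameter $B^{-1}$. As $B\to\infty$, its solution converges uniformly on $[0,L/3]$ to the solution for $B^{-1}=0$, described by \eqref{eq:chain}. The latter satisfies $\sum_jx_j^2+\sum_jy_j^2\le L+1$ by \eqref{eq:cons}. Both estimates follow.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:res}}

Fix $s>1$, $K>0$ and $\delta>0$. The quantities $a_0,r_0,r_1$ depend only on $W$, and $s>1$. We can therefore choose $L\ge24$ so large that
\begin{equation}\label{eq:L}
\frac12\,r_0^{2s}\Big(\frac L{40}\Big)^s\ge K^2\big(|a_0|^{2s}+Lr_1^{2s}+1\big).
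\end{equation}
Take $\eta$, $\Lambda$ and $B$ as in Proposition \ref{pr:largeB}, with $B\ge1$ and $\delta B\ge2L+3$. Then take the auxiliary modes given by Lemma \ref{le:tune}. Let $Z$ be the solution with datum \eqref{eq:datum}, and set $\tau_*:=L/(3B)$.

By (P1) and (T3),
\[
0<[Z(0)]_s^2\le|a_0|^{2s}+Lr_1^{2s}+1 .
\]
Since $|a_j|^2\ge jr_0^2$, Proposition \ref{pr:largeB} gives
\[
[Z(\tau_*)]_s^2\ge r_0^{2s}\sum_jj^s|z_{a_j}(L/3)|^2\ge\frac12\,r_0^{2s}\Big(\frac L{40}\Big)^s .
\]
By \eqref{eq:L}, the first inequality in \eqref{eq:goal} holds. The set $\Lambda'$ has $2L+1$ elements, so the Cauchy--Schwarz inequality and (T3) give, on $[0,\tau_*]$,
\[
\sum_{n\ne0}|Z_n|\le\sqrt{(2L+1)(L+2)}+1\le2L+3\le\delta B .
\]
The total mass is at least $B^2$, so the second inequality in \eqref{eq:goal} holds as well. This proves Theorem \ref{th:res}. \qed

\appendix
\section{The Cauchy problem in the Wiener algebra}

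We record the standard facts used in Proposition \ref{pr:approx}.

\begin{lemma}\label{le:cauchy}
Let $\hV$ be bounded, real and even. For every smooth initial datum, \eqref{eq:H} has a unique maximal solution in $C([0,T_{\max});\ell^1)$. It is smooth and conserves the mass. If $T_{\max}<\infty$, its $\ell^1$ norm is unbounded. If the datum has Fourier support in $q\Z^d$, so does the solution.
\end{lemma}

\begin{proof}
For $p\ge0$ let $\|u\|_p:=\sum_n(1+|n|)^p|u_n|$, and put $G(u):=(V*|u|^2)u$. The linear flow is an isometry for each of these norms. By Young's inequality, $G$ is Lipschitz on bounded sets for each of them, and
\[
\|G(u)\|_p\le3^{p+1}\sup_k|\hV(k)|\;\|u\|_0^2\,\|u\|_p .
\]
The contraction principle gives existence, uniqueness and the continuation criterion. It can be applied in the closed subspace of functions with Fourier support in $q\Z^d$, which $G$ preserves. By the last estimate and Gronwall's lemma, every $\|u(t)\|_p$ stays finite as long as $\|u(t)\|_0$ is bounded. Hence $u$ is smooth in $x$, and by the equation also in $t$. The mass is conserved because $V*|u|^2$ is real.
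\end{proof}

\end{document}
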